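# Equidistribution, entropy and Lattès rigidity for uniformly quasiregular maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a uniformly quasiregular map of degree $d\ge2$ on a closed $n$-manifold, and let $\mu$ be its Okuyama–Pankka equilibrium measure. With no further hypothesis, we prove that:

- the preimages of every non-exceptional point equidistribute to $\mu$ exponentially fast;
- $f$ has entropy $\log d$, and $\mu$ is its unique measure of maximal entropy;
- repelling periodic points are dense in the Julia set;
- either $\mu$ has dimension less than $n$, or $f$ is a Lattès map.

The last result proves Kangasniemi's conjecture that every such map on a manifold other than a rational cohomology sphere is a Lattès map. It also determines, up to homeomorphism, the simply connected 4-manifolds that carry such maps.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented Riemannian $n$-manifold of volume 1, with $n\ge2$. A continuous $W^{1,n}_{\rm loc}$ map $g$ between oriented Riemannian $n$-manifolds is *$K$-quasiregular* if $\|Dg\|^n\le KJ_g$ almost everywhere. We write $i(x,g)$ for its local index and $\mathcal B_g$ for its branch set.

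We fix a map $f\colon M\to M$ of degree $d\ge2$ that is *uniformly quasiregular*: all its iterates are $K$-quasiregular for one $K$. Let $\mathcal J$ be its Julia set, and let $\mathcal E$ be the finite set of points with finite backward orbit. Okuyama and Pankka [OP1] constructed the equilibrium measure
$$\mu=\lim_{k\to\infty} d^{-k}(f^k)^*\mathrm{vol}.$$

### Previous results

For rational maps, the basic theorems on this measure are due to Lyubich [Ly], Freire–Lopes–Mañé [FLM], Mañé [Ma] and Zdunik [Zd]. For $n\ge3$ the branch set is infinite unless it is empty, and $f$ need not be differentiable $\mu$-almost everywhere. To my knowledge, the best results in these dimensions were the following.

* **Preimages.** The measures $d^{-k}(f^k)^*\delta_a$ converge to $\mu$ for $a$ outside a set of Hausdorff dimension at most $n-1$ [OP1].
* **Entropy.** Following Gromov, Kangasniemi, Okuyama, Pankka and Sahlsten [KOPS] proved $h_{\rm top}(f)\le\log d$. They proved equality when $M$ is not a rational cohomology sphere. They left the remaining case, including $S^n$, open.
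* **Periodic points.** Density of repelling periodic points in $\mathcal J$ was known under extra hypotheses. For example, it suffices that $\mathcal J$ has topological dimension greater than $n-2$, or that $\mathcal J$ is not contained in the closure of the forward orbit of $\mathcal B_f$. These results are due to Hinkkanen–Martin–Mayer, Siebert and Okuyama–Pankka; see [HMM, OP2].
* **Rigidity.** Martin and Mayer [MM] showed that a map of $S^n$, $n\geq 3$, whose conical points have positive volume is of Lattès type. For maps satisfying expansion hypotheses, see Haïssinsky–Pilgrim [HP] and Li–Pankka–Zheng [LPZ]. Kangasniemi [K1, Theorem 1.2] proved that $\mu\ll\mathrm{vol}$ if $M$ is not a rational cohomology sphere. He asked whether $f$ must then be a Lattès map [K1, Question 1.3], and this is stated as a conjecture in [KOPS].

### New results

**Theorem A.** For every compact $X\subset M\setminus\mathcal E$ there are $C>0$ and $\theta<1$ such that, for all $a\in X$, $k\ge1$ and Lipschitz $\varphi$,
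$$\Big|d^{-k}\sum_{x\in f^{-k}(a)}i(x,f^k)\varphi(x)-\int\varphi\,d\mu\Big|\le C\theta^k\operatorname{Lip}\varphi .$$
Thus $d^{-k}(f^k)^*\delta_a\to\mu$ if and only if $a\notin\mathcal E$.

**Theorem B.** We have $h_{\rm top}(f)=\log d$, and $\mu$ is the unique invariant probability measure of entropy $\log d$. Every ergodic measure of positive entropy gives zero mass to $\mathcal B_f$.

Call a fixed point $p$ of $f^k$ *repelling* if $f^k$ has an inverse branch $g$ on a ball $B\ni p$ with $g(B)\Subset B$ and $g^m\to p$ uniformly on $B$.

**Theorem C.** There are finite sets $P_k\subset\mathcal J$ of repelling fixed points of $f^k$ such that $d^{-k}\sum_{p\in P_k}\delta_p\to\mu$. In particular, repelling periodic points are dense in $\mathcal J$.

A *crystallographic uniformization* of $M$ is a surjective quasiregular map $\Theta\colon\mathbb R^n\to M$ whose fibres are the orbits of a discrete cocompact group $\Gamma$ of orientation-preserving isometries. We call $f$ a *chaotic Lattès map* if
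$$f\circ\Theta=\Theta\circ A$$
for such a $\Theta$ and an expanding linear similarity $A$ with $A\Gamma A^{-1}\subset\Gamma$.

**Theorem D.** The following are equivalent.

1. Every Borel set of full $\mu$-measure has Hausdorff dimension $n$.
2. $\mu\ll\mathrm{vol}$.
3. $f$ is a chaotic Lattès map.

**Corollary E.** Suppose $M$ is not a rational cohomology sphere. Then every uniformly quasiregular map of $M$ of degree at least 2 is a chaotic Lattès map. Such a map exists if and only if $M$ has a crystallographic uniformization.

**Corollary F.** A closed simply connected 4-manifold carrying a uniformly quasiregular map of degree at least 2 is homeomorphic to $S^4$, $\mathbb{CP}^2$ or $S^2\times S^2$. All three types occur.

For comparison, the closed simply connected 4-manifolds receiving a nonconstant quasiregular map from $\mathbb R^4$ are, up to homeomorphism, $\#^k(S^2\times S^2)$ and $\#^i\mathbb{CP}^2\#^j\overline{\mathbb{CP}}{}^2$ with $i,j,k\le3$ [HeP]. Kangasniemi [K2] had excluded uniformly quasiregular dynamics on some of these, including $\#^2(S^2\times S^2)$.

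Martin and Mayer conjectured that on $S^n$, $n\ge3$, the weaker hypothesis $\mathrm{vol}(\mathcal J)>0$ already forces $f$ to be Lattès. We do not settle that conjecture.

### Method

The central observation (Section 4) is that positive entropy alone forces bounded geometry. At a typical point, on at least half of all dyadic scales, some iterate magnifies a small ball to definite size, and these magnifications form a precompact family with nonconstant limits. This replaces both Pesin theory and the counting of critical values.

Several ideas are adapted from other work.

- Section 3 plays an integral estimate against a bound on multiplicities, as Dinh and Sibony [DS] do.
- The comparison of scales and times resembles arguments of Przytycki, Rivera-Letelier and Smirnov [PRS].
- The counting arguments in Section 5 follow Lyubich [Ly] and Briend–Duval [BD].
- Section 6 is in the spirit of local entropy averages [HS].
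- The blow-up of a conformal structure in Section 7 goes back to Tukia [Tu] and Martin–Mayer [MM].

## 2. Tools

We write $|x-y|$ for the distance on $M$ and $\mathbb B(r)$ for the ball of radius $r$ about $0$ in $\mathbb R^n$, with $\mathbb B=\mathbb B(1)$. Fix $\delta_0\in(0,1)$ so small that exponential charts are 2-bilipschitz on balls of radius $10\delta_0$. Positive constants $c,C$ may change from line to line.

We use the following standard facts; see [Ri, IM2, Vu].

**(Q1)** A nonconstant quasiregular map $g$ on a domain is open, discrete and sense-preserving, and satisfies the change of variables formula. Images and preimages of null sets are null. The set $\mathcal B_g$ is closed and null, and has topological dimension at most $n-2$. Also $J_g\in L^p_{\rm loc}$ for some $p>1$.

If $U$ is a relatively compact component of the preimage of a domain $V$, then $g\colon U\to V$ is proper and onto. Every point of $V$ has $\deg(g|U)$ preimages in $U$, counted with local index.

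**(Q2)** Locally uniform limits of quasiregular maps with a common dilatation bound are quasiregular, possibly constant. A bounded $K'$-quasiregular map $g\colon\mathbb B\to\mathbb R^n$ satisfies
$$\operatorname{diam}g(\mathbb B(s))\le Cs^\alpha\operatorname{diam}g(\mathbb B),\qquad 0<s<1,$$
where $C,\alpha>0$ depend only on $n$ and $K'$.

**(Q3)** Let $g\colon\Omega\to M$ be nonconstant and quasiregular. For $\eta\in C_c(\Omega)$, the function $g_*\eta(y)=\sum_{g(x)=y}i(x,g)\eta(x)$ is continuous. The pullback measure is given by
$$g^*\mu(S)=\int\sum_{x\in S\cap g^{-1}(y)}i(x,g)\,d\mu(y).$$
If quasiregular maps $g_j$ converge locally uniformly to $g$, then $g_j^*\mu\to g^*\mu$ weakly on $\Omega$.

To see the last claim, let $y_j\to y$. For large $j$, the $g_j$-preimages of $y_j$ in $\operatorname{spt}\eta$ lie near the finitely many $g$-preimages $x$ of $y$ there. By stability of degree, their total index near $x$ is $i(x,g)$. Hence $(g_j)_*\eta\to g_*\eta$ uniformly.

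**(Q4) Ring capacity.** Suppose a continuous $v\in W^{1,n}(\mathbb R^n)$ vanishes outside a ball of radius $R$ and equals 1 on a continuum $F$. Then
$$\operatorname{diam}F\le CR\exp\Big(-c\Big(\int|\nabla v|^n\Big)^{-1/(n-1)}\Big).$$

**(Q5) Rescaling and Picard theorems** ([IM2, Theorem 19.9.3], [HR]). Suppose a sequence of $K'$-quasiregular maps $g_j$ into $M$ is not normal at $z\in\mathbb R^n$. Then, along a subsequence, there are $z_j\to z$ and $s_j\to0$ such that $g_j(z_j+s_j\,\cdot)$ converges locally uniformly to a nonconstant quasiregular map $\mathbb R^n\to M$. Such a map omits only finitely many points.

From [OP1] we use the following facts. The measure $\mu$ is an invariant, ergodic, non-atomic probability measure with $f^*\mu=d\cdot\mu$ and $\operatorname{spt}\mu=\mathcal J$. The set $\mathcal E$ is a finite union of superattracting cycles.

In particular, $\mathcal E$ has arbitrarily small open neighbourhoods $W\subset M\setminus\mathcal J$ such that $f(W)\subset W$ and all orbits in $W$ converge to $\mathcal E$. We call the complements $X=M\setminus W$ *admissible*. They are compact, contain $\mathcal J$, and satisfy $f^{-1}X\subset X$.

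## 3. Equidistribution

Let $L=d^{-1}f_*$. For a smooth, possibly vector-valued, function $\varphi$, put $u_k=L^k\varphi$. Then $u_k$ is continuous and belongs to $W^{1,n}(M)$ [HKM, Lemmas 14.30–14.31].

Off the closed null set $f^k(\mathcal B_{f^k})$ we have locally $u_k=d^{-k}\sum\varphi\circ g_i$, where the $g_i$ are the inverse branches of $f^k$. By convexity,
$$|\nabla u_k|^n\le Cd^{-k}(\operatorname{Lip}\varphi)^n\sum_i J_{g_i}.$$
The last sum has integral 1, so
$$\|\nabla u_k\|_n\le Cd^{-k/n}\operatorname{Lip}\varphi.\tag{1}$$

Let $\bar u_k=\int u_k\,d\mathrm{vol}$, which tends to $\mu(\varphi)$. We have
$$\bar u_{k+1}-\bar u_k=\int(u_k-\bar u_k)\,\frac{J_f}{d}\,d\mathrm{vol}.$$
Since $J_f\in L^p$ for some $p>1$, the Sobolev–Poincaré inequality bounds this by $C\|\nabla u_k\|_n$. Summing gives $|\bar u_k-\mu(\varphi)|\le Cd^{-k/n}\operatorname{Lip}\varphi$.

Write $u_B$ for the mean of $u$ over $B$. For $2r\le R\le\delta_0$, the Poincaré inequality on dyadic annuli and Hölder's inequality give
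$$|u_{B(a,r)}-u_{B(a,R)}|\le C\big(\log(R/r)\big)^{\frac{n-1}n}\|\nabla u\|_{L^n(B(a,R))}.$$
Also $|(u_k)_{B(a,R)}-\bar u_k|\le C_R\|\nabla u_k\|_n$. Consequently
$$|(u_k)_{B(a,r)}-\mu(\varphi)|\le C\big(\log\tfrac1r\big)^{\frac{n-1}n}\|\nabla u_k\|_{L^n(B(a,R))}+C_Rd^{-k/n}\operatorname{Lip}\varphi,\tag{2}$$
where $C$ is independent of $R$.

It remains to compare $u_k(a)$ with a mean value. Call a set $U$ *$(k,\delta)$-small* if $\operatorname{diam}f^j(U)\le\delta$ for $0\le j\le k$.

**Lemma 1.** Let $0<\delta\le\delta_0$, $\beta>1$, $C_0\ge1$ and $a\in M$. Assume:

> $(*)$ For every $k$, every $(k,\delta)$-small set contains at most $C_0\beta^k$ points of $f^{-k}(a)$, counted with index.

Then there is $C_1=C_1(f,\delta,\beta,C_0)$ with the following property. If $t\ge1$ and $r=\exp(-C_1t\beta^{k/(n-1)})$, then every component of $f^{-k}B(a,r)$ has diameter at most $e^{-t}$.

*Proof.* Put $b=\beta^{1/(n-1)}$. Suppose that $R\le\delta/2$ and that all components of $f^{-k}B(a,R)$ are $(k,\delta)$-small. Let $U'$ be one of them, and let $U\subset U'$ be a component of $f^{-k}B(a,Re^{-T})$, where $T>0$.

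The function $\chi(y)=\min\{1,T^{-1}\log^+(R/|y-a|)\}$ satisfies $\int|\nabla\chi|^n\le CT^{1-n}$. Let $v=\chi\circ f^k$ on $U'$ and $v=0$ elsewhere. This is a continuous Sobolev function, equal to 1 on $\overline U$. By $(*)$,
$$\int|\nabla v|^n\le K\deg(f^k|U')\int|\nabla\chi|^n\le C\beta^kT^{1-n}.$$
Applying (Q4) in a chart gives
$$\operatorname{diam}U\le C\exp(-cT/b^k).\tag{3}$$

Since $f$ is discrete and $M$ is compact, there is $\delta'>0$ such that a connected set whose $f$-image has diameter at most $\delta'$ has diameter at most $\delta$. Take $T=C_2b^k$, with $C_2$ so large that the right side of (3) is at most $\delta'$. Then all components of $f^{-k-1}B(a,Re^{-T})$ are $(k+1,\delta)$-small.

Set $R_0=\delta/2$ and $R_{k+1}=R_k\exp(-C_2b^k)$. By induction, all components of $f^{-k}B(a,R_k)$ are $(k,\delta)$-small. Since $b>1$, we have $\log(1/R_k)\le Cb^k$. A final application of (3), with $R=R_k$ and $T$ a large multiple of $tb^k$, proves the lemma. ∎

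Let $r$ be as in the lemma and $y\in B(a,r)$. Each component of $f^{-k}B(a,r)$ contains equally many preimages of $a$ and of $y$, counted with index. Hence $|u_k(y)-u_k(a)|\le e^{-t}\operatorname{Lip}\varphi$. So, under $(*)$ and for $2r\le R\le\delta_0$, inequality (2) gives
$$|u_k(a)-\mu(\varphi)|\le Ct\beta^{k/n}\|\nabla u_k\|_{L^n(B(a,R))}+\big(e^{-t}+C_Rd^{-k/n}\big)\operatorname{Lip}\varphi.\tag{4}$$

We use (4) twice. The first use is in the borderline case $\beta=d$, where $(*)$ is trivial.

**Lemma 2.** If $f^{-k}(a)$ is a single point for every $k$, then $a\in\mathcal E$.

*Proof.* Let $V$ be the set of such points. Since $f^{-1}V\subset V$, it suffices to show that $V$ is finite.

Let $\varphi$ be a smooth embedding of $M$ in the unit sphere of a Euclidean space. As $\mu$ is not a point mass, $\eta=1-|\mu(\varphi)|$ is positive. For $a\in V$ we have $|u_k(a)|=1$, so the left side of (4) is at least $\eta$. Fix $t$ with $e^{-t}\operatorname{Lip}\varphi\le\eta/2$.

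Given distinct $a_1,\dots,a_m\in V$, choose $R$ so that the balls $B(a_i,R)$ are disjoint. For large $k$, inequality (4) with $\beta=d$ gives
$$d^k\int_{B(a_i,R)}|\nabla u_k|^n\ge c,$$
where $c>0$ is independent of $m$ and $R$. Summing over $i$ and using (1) bounds $m$. ∎

**Lemma 3.** For every admissible $X$ there are $\delta$, $C_0$ and $\beta\in(1,d)$ such that $(*)$ holds for all $a\in X$.

*Proof.* Since $f$ is open, the function $a\mapsto\operatorname{diam}f^{-N}(a)$ is lower semicontinuous. The open sets where it is positive increase with $N$, and they cover $X$ by Lemma 2. So there are $N$ and $\delta\in(0,\delta_0]$ with $\operatorname{diam}f^{-N}(a)>\delta$ for all $a\in X$.

A set of diameter at most $\delta$ therefore contains at most $d^N-1$ points of $f^{-N}(a)$, counted with index. Since $f^{-1}X\subset X$ and indices multiply, a $(k,\delta)$-small set contains at most $d^N(d^N-1)^{k/N}$ points of $f^{-k}(a)$. Choose $\beta\in(1,d)$ with $\beta^N\ge d^N-1$. ∎

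**Proof of Theorem A.** We may assume that $X$ is admissible and, by approximation, that $\varphi$ is smooth. Apply (4) with $\beta$ from Lemma 3, $t=k$ and $R=\delta_0$. By (1),
$$|u_k(a)-\mu(\varphi)|\le C\big(k(\beta/d)^{k/n}+e^{-k}+d^{-k/n}\big)\operatorname{Lip}\varphi.$$
For $a\in\mathcal E$, the pullbacks of $\delta_a$ stay on a finite set, so they cannot converge to $\mu$. ∎

By dominated convergence, $\mu$ is the only probability measure $m$ with $f^*m=d\cdot m$ and $m(\mathcal E)=0$.

## 4. Positive entropy gives good scales

Define the Bowen balls
$$B_k(x,\delta)=\{y:|f^jy-f^jx|\le\delta\text{ for }0\le j\le k\}.$$
All entropies are finite, since $h_{\rm top}(f)\le\log d$ [KOPS]. For a non-atomic ergodic measure $\nu$, the Brin–Katok theorem [BK] states that
$$h_\nu(f)=\lim_{\delta\to0}\liminf_{k\to\infty}-\tfrac1k\log\nu(B_k(x,\delta))\quad\text{for }\nu\text{-a.e. }x.$$
For fixed $\delta$, the lower limit does not increase when $x$ is replaced by $f(x)$. It is therefore constant almost everywhere.

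By Lemma 3 and the identity $\mu=d^{-k}(f^k)^*\mu$, a $(k,\delta)$-small Borel set has $\mu$-measure at most $C_0(\beta/d)^k$ when $\delta$ is small. Hence $h_\mu(f)>0$, and everything in this section applies to $\mu$.

Now let $\nu$ be any ergodic measure of positive entropy. Fix $0<h<h_\nu(f)$. Fix any $\delta\in(0,\delta_0]$ so small that, for $\nu$-a.e. $x$,
$$\nu(B_k(x,2\delta))\le e^{-hk}\quad\text{for all large }k.\tag{5}$$
For $j$ with $2^{-j}\le\delta/2$, define
$$\tau_j(x)=\inf\{k\ge0:\operatorname{diam}f^k(B(x,2^{-j}))>\delta\}.$$
This sequence is positive and nondecreasing, and tends to infinity. For $k<\tau_j(x)$ we have $B(x,2^{-j})\subset B_k(x,\delta)$.

Covering $M$ by $O(r^{-n})$ balls of radius $r/2$ shows that the set $\{x:\nu(B(x,r))<r^{n+1}\}$ has measure $O(r)$. By Borel–Cantelli, almost every $x$ satisfies $\nu(B(x,2^{-j}))\ge2^{-(n+1)j}$ for large $j$. Comparing this with (5), we find an integer $\Lambda=\Lambda(n,h)$ such that, for $\nu$-a.e. $x$,
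$$\tau_j(x)\le\Lambda j\quad\text{for all large }j.\tag{6}$$

Call $j$ a *good scale* for $x$ if $\tau_{j+1}(x)\le\tau_j(x)+2\Lambda<\infty$. For a good scale, identify $T_xM$ with $\mathbb R^n$ by a positively oriented orthonormal basis, and define
$$g_{x,j}(z)=f^{\tau_j(x)-1}\big(\exp_x(2^{-j}z)\big),\qquad z\in\mathbb B.$$

**Proposition 4.** For $\nu$-a.e. $x$, the good scales have lower density at least $1/2$. Every sequence of maps $g_{x,j}$ at good scales, with $x$ and $j$ both allowed to vary, has a subsequence converging locally uniformly to a nonconstant quasiregular map.

*Proof.* At a scale that is not good, $\tau_j$ increases by more than $2\Lambda$. By (6), there are at most $l/2+O(1)$ such scales up to $l$.

The maps $g_{x,j}$ have a common dilatation bound, and their images have diameter at most $\delta$. By (Q2) they form a normal family. At a good scale, some $f^s$ with $s\le2\Lambda+1$ sends $g_{x,j}(\mathbb B(1/2))$ to a set of diameter greater than $\delta$. Uniform continuity of these finitely many iterates bounds $\operatorname{diam}g_{x,j}(\mathbb B(1/2))$ from below. So no limit is constant. ∎

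In particular, $\nu$-almost every point is conical in the sense of [MM].

Let $U_k(x,\rho)$ be the component of $f^{-k}B(f^kx,\rho)$ containing $x$. Given $\rho$ and $D$, put
$$\mathcal A_k=\{x: U_k(x,\rho)\text{ is }(k,\delta)\text{-small and }\deg(f^k|U_k(x,\rho))\le D\}.$$
The degree and the diameters involved are lower semicontinuous in $x$, so $\mathcal A_k$ is closed. Since $f(U_{k+1}(x,\rho))=U_k(fx,\rho)$, we have $f(\mathcal A_{k+1})\subset\mathcal A_k$.

**Proposition 5.** There are $\rho>0$, $D$ and $c_0>0$ such that $\nu(\mathcal A_k)\ge c_0$ for all $k$.

*Proof.* We first claim that there are $\rho$ and $D$ with the following property. For every $g=g_{x,j}$ at a good scale, the component of $g^{-1}B(g(0),\rho)$ containing $0$ is relatively compact in $\mathbb B$ and has degree at most $D$.

Otherwise, take maps $g_m$ violating this for $\rho=1/m$ and $D=m$, and pass to a nonconstant limit $g$. Choose $s<1$ so that $0$ is the only preimage of $g(0)$ in $\overline{\mathbb B(s)}$. For large $m$, the distance from $g_m(0)$ to $g_m(\partial\mathbb B(s))$ is bounded below, and $g_m(0)$ has exactly $i(0,g)$ preimages in $\mathbb B(s)$, counted with index. This is a contradiction.

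Thus $x\in\mathcal A_{\tau_j(x)-1}$ whenever $j$ is good for $x$.

Next, apply (Q2) to $f^{\tau_j(x)-1}$ on $B(x,2^{-j})$. The image of $B(x,2^{-j-p})$ has diameter at most $C2^{-p\alpha}$. For a sufficiently large fixed $p$, one more application of $f$ leaves this diameter at most $\delta$. Hence $\tau_{j+p}(x)>\tau_j(x)$ whenever $\tau_j(x)$ is finite, so each time arises from at most $p$ scales.

By (6) and Proposition 4, for almost every $x$ the set $\{k:x\in\mathcal A_k\}$ has lower density at least $c_0=1/(2p\Lambda)$. Fatou's lemma gives
$$\liminf_{l\to\infty}\frac1l\sum_{k<l}\nu(\mathcal A_k)\ge c_0.$$
The sequence $\nu(\mathcal A_k)$ is nonincreasing, because $\mathcal A_{k+1}\subset f^{-1}\mathcal A_k$. The proposition follows. ∎

Let $\hat\nu$ be the natural extension of $\nu$ to the space of backward orbits $\hat x=(x_0,x_{-1},\dots)$. It is invariant and ergodic under the shift $\sigma\hat x=(x_{-1},x_{-2},\dots)$. Call $\hat x$ *$r$-regular* if $f^k$ is injective on $U_k(x_{-k},r)$ for every $k$. Call it *regular* if it is $r$-regular for some $r>0$.

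**Proposition 6.** $\hat\nu$-almost every backward orbit is regular. In particular, $\nu(\mathcal B_f)=0$.

*Proof.* The sets $\{\hat x:x_{-k}\in\mathcal A_k\}$ decrease, so their intersection has measure at least $c_0$. On this intersection, the integers $\deg(f^k|U_k(x_{-k},\rho))$ are nondecreasing and bounded. They are therefore constant for $k\ge l$, where $l$ depends on $\hat x$. Then
$$f^{k-l}\colon U_k(x_{-k},\rho)\to U_l(x_{-l},\rho)$$
has degree one for all $k\ge l$, so $\sigma^l\hat x$ is regular.

Thus the set of regular orbits has positive measure. It is mapped into itself by $\sigma$, so it has full measure. Finally, a regular orbit has $x_{-1}\notin\mathcal B_f$. ∎

## 5. Entropy and periodic points

### Proof of Theorem B

By [KOPS, Theorem 1.3], if $\mu(\mathcal B_f)=0$ then $h_\mu(f)=h_{\rm top}(f)=\log d$. Proposition 6 supplies this hypothesis and the last assertion of the theorem.

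For uniqueness, by ergodic decomposition it suffices to show that an ergodic $\nu\ne\mu$ of positive entropy has $h_\nu(f)<\log d$. Fix an admissible $X$. Points of $M\setminus X$ converge to $\mathcal E$ and $\nu$ has no atoms, so $\nu(X)=1$ by recurrence. Choose a smooth real $\varphi$ with
$$|\varphi|\le1,\qquad\mu(\varphi)=0,\qquad\nu(\varphi)=3\eta>0.$$
Write $S_k=\sum_{j<k}\varphi\circ f^j$.

By Theorem A, the functions $L^NS_N=\sum_{j=1}^NL^j\varphi$ are bounded on $X$, uniformly in $N$. Fix $N$ so that $L^NS_N\le N\eta/4$ on $X$, and let $t=\eta/(4N)$. Then on $X$,
$$L^Ne^{tS_N}\le1+tN\eta/4+t^2N^2\le e^{tN\eta/2}.$$
We have $L^{k+N}e^{tS_{k+N}}=L^k(e^{tS_k}L^Ne^{tS_N})$ and $f^{-1}X\subset X$. Iterating gives $L^ke^{tS_k}\le Ce^{tk\eta/2}$ on $X$. With $\kappa=t\eta/2$, Chebyshev's inequality yields
$$\#\{z\in f^{-k}(y):S_k(z)\ge\eta k\}\le Cd^ke^{-\kappa k}\qquad(y\in X).\tag{7}$$

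Let $0<h<h_\nu(f)$. Choose $\delta$ so that (5) holds and $\delta\operatorname{Lip}\varphi\le\eta$. Take $\rho$, $c_0$ and $\mathcal A_k$ from Proposition 5, and a finite $\rho/2$-dense subset $Y$ of $X$. Let $Z_k$ consist of those $x\in\mathcal A_k$ for which
$$f^kx\in X,\qquad S_k(x)\ge2\eta k,\qquad\nu(B_k(x,2\delta))\le e^{-hk}.$$
By (5) and the ergodic theorem, $\nu(Z_k)\ge c_0/2$ for large $k$.

If $x\in Z_k$, the $(k,\delta)$-small set $U_k(x,\rho)$ contains a point $z\in f^{-k}Y$. This point satisfies $S_k(z)\ge\eta k$ and
$$x\in B_k(z,\delta)\subset B_k(x,2\delta).$$
By (7), $Z_k$ is thus covered by at most $C\,\#Y\,d^ke^{-\kappa k}$ sets of measure at most $e^{-hk}$. Hence $h\le\log d-\kappa$. As $\kappa$ does not depend on $h$, we get $h_\nu(f)\le\log d-\kappa$. ∎

### Proof of Theorem C

**Most inverse branches exist.** For $y\in\mathcal J$, let $N_k(y,r)$ be the set of $z\in f^{-k}(y)$ such that $f^k$ is injective on $U_k(z,r)$. Since $f(N_{k+1})\subset N_k$, the numbers $q_k(y,r)=d^{-k}\#N_k(y,r)$ decrease to a limit $q(y,r)\le1$.

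The identity $(f^k)^*\mu=d^k\mu$ gives
$$\int q_k(y,r)\,d\mu(y)=\mu\{z:f^k\text{ is injective on }U_k(z,r)\}\ge\hat\mu\{r\text{-regular orbits}\}.$$
By Proposition 6 and monotonicity in $r$, we have $q(y,r)\to1$ as $r\to0$ for $\mu$-a.e. $y$.

**They equidistribute.** Put $m_k=d^{-k}\sum_{z\in N_k(y,r)}\delta_z$. For $k\ge l$ we have $m_k\le d^{l-k}(f^{k-l})^*m_l$. By Theorem A, the right side tends to $q_l(y,r)\mu$. So every limit of $(m_k)$ is at most $q(y,r)\mu$. Every limit also has mass $q(y,r)$, and hence
$$m_k\to q(y,r)\mu.\tag{8}$$

**They contract.** Fix $B=B(y,r)$ with $y\in\mathcal J$, $r\le\delta_0$ and $\mu(\partial B)=0$. Each $z\in N_k(y,2r)$ determines a $K^{n-1}$-quasiconformal inverse branch $g_z$ of $f^k$ on $B(y,2r)$. Their images are disjoint. After discarding at most $d^{k/2}$ branches, each image has volume at most $d^{-k/2}$, so $\int\|Dg_z\|^n\le Cd^{-k/2}$.

By Fubini's theorem and the Sobolev embedding on $(n-1)$-spheres, there is $s\in(r,2r)$ such that $g_z(\partial B(y,s))$ lies in a ball $B'$ of radius $\varepsilon_k=Cd^{-k/(2n)}$. For large $k$, the set $M\setminus B'$ is connected and misses the boundary of $g_z(B(y,s))$. Its volume is too large for it to lie inside $g_z(B(y,s))$. Hence $g_z(\overline B)\subset B'$.

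**They give repelling points.** If also $z\in B(y,r-2\varepsilon_k)$, then $g=g_z$ maps $\overline B$ into $B$. By Brouwer's theorem it has a fixed point $p$, and $|p-z|\le2\varepsilon_k$.

The iterates $g^m$ are inverse branches of iterates of $f$. They are therefore uniformly quasiconformal, and they form a normal family on $B$. Their images of the nonempty open set $B\setminus g(\overline B)$ are pairwise disjoint, so their energies on this set tend to zero. Every limit is thus constant on some open set. By (Q1) it is constant on $B$, with value $p$. Since $g(B)\Subset B$, the convergence $g^m\to p$ is uniform. So $p$ is repelling, and $p=\lim g^m(y)\in\mathcal J$.

Distinct branches give distinct points $p$. By (8), these points, each with weight $d^{-k}$, equidistribute to $q(y,2r)\mu|_B$.

Finally, let $\varepsilon>0$. The Vitali–Besicovitch covering theorem provides finitely many disjoint balls as above, each with $q(y,2r)\ge1-\varepsilon$, and of total $\mu$-measure at least $1-\varepsilon$. The resulting repelling points equidistribute to a measure that is at most $\mu$ and has mass at least $(1-\varepsilon)^2$. A diagonal choice with $\varepsilon\to0$ gives the sets $P_k$. Density follows because $\operatorname{spt}\mu=\mathcal J$. ∎

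## 6. Full dimension implies absolute continuity

From now on, good scales are those of Section 4 for $\nu=\mu$. We write $\mathcal L$ for Lebesgue measure on $\mathbb R^n$.

**Lemma 7.** Let $g_j,g$ be nonconstant quasiregular maps from a domain $\Omega\subset\mathbb R^n$ to $M$, with $g_j\to g$ locally uniformly. Suppose $g_j^*\mu=c_jm_j$, where $c_j>0$ and $m_j\to\mathcal L$ weakly on $\Omega$. Then $c_j\to c\in(0,\infty)$ and $g^*\mu=c\mathcal L$.

*Proof.* By (Q3), $c_j$ has a finite limit $c$ and $g^*\mu=c\mathcal L$. Every point of $\Omega$ is a limit of points $z_j\in\operatorname{spt}m_j\subset g_j^{-1}\mathcal J$. So the open set $g(\Omega)$ lies in $\mathcal J=\operatorname{spt}\mu$, and has positive $\mu$-measure. Hence $c>0$. ∎

**Proof of (1)⇒(2) in Theorem D.** Suppose $\mu$ charges a set $N$ of zero volume. Then $\bigcup_kf^{-k}N$ has zero volume and, by ergodicity, full $\mu$-measure. By (Q1), $g^*\mu$ is then singular for every nonconstant quasiregular map $g$ into $M$.

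Cover $M$ by finitely many cubes, each identified with $[0,1)^n$ by a smooth oriented bilipschitz chart, and work in one of them. Let $Q_j(x)$ be the half-open dyadic cube of side $2^{-j}$ containing $x$. For a dyadic cube $Q$ with $\mu(Q)>0$, let $T_Q\colon[0,1)^n\to Q$ be the homothety, and put $\mu_Q=T_Q^*\mu/\mu(Q)$.

Fix $j_0$ such that $Q_{j+j_0}(x)\subset B(x,2^{-j-1})$ always holds. Call $Q$ *good* if $\mu(Q)>0$ and $Q=Q_{j+j_0}(x)$ for some $x$ and some good scale $j$ of $x$.

*No sequence of good cubes has $\mu_Q\to\mathcal L$.* Indeed, with $k=\tau_j(x)-1$, the map $f^k\circ T_Q$ is $g_{x,j}$ precomposed with a uniformly bilipschitz embedding of the unit cube in $\mathbb B(1/2)$. By Proposition 4, a subsequence converges on $(0,1)^n$ to a nonconstant quasiregular map $g$. Moreover,
$$(f^k\circ T_Q)^*\mu=d^k\mu(Q)\,\mu_Q.$$
If $\mu_Q\to\mathcal L$, Lemma 7 gives $g^*\mu=c\mathcal L$ with $c>0$. This contradicts singularity.

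For $m\ge1$, define
$$H_m(Q)=\sum_{Q'}\Big(2^{-nm}\frac{\mu(Q')}{\mu(Q)}\Big)^{1/2}\le1,$$
where $Q'$ ranges over the dyadic subcubes $m$ generations below $Q$. We have
$$2-2H_m(Q)=\sum_{Q'}\Big(\sqrt{\mu(Q')/\mu(Q)}-2^{-nm/2}\Big)^2.$$
So if cubes $Q^{(m)}$ satisfy $H_m(Q^{(m)})\to1$ as $m\to\infty$, then $\mu_{Q^{(m)}}\to\mathcal L$. It follows that there are $m$ and $\eta>0$ with $H_m(Q)\le e^{-\eta}$ for every good cube.

For each $i\in\{0,\dots,m-1\}$, consider
$$X_l(x)=\Big(\frac{\mathcal L(Q_{i+lm}(x))}{\mu(Q_{i+lm}(x))}\Big)^{1/2}\prod_{s=0}^{l-1}H_m(Q_{i+sm}(x))^{-1}.$$
By the definition of $H_m$, this is a nonnegative martingale with respect to $\mu$. It is therefore bounded for $\mu$-a.e. $x$.

By Proposition 4, for almost every $x$ there is an $i$ such that the set of $s$ with $Q_{i+sm}(x)$ good has upper density at least $1/2$. For this $i$, the product is at least $e^{\eta l/3}$ for infinitely many $l$. Putting $\varepsilon=\eta/(2m)$, we conclude that for $\mu$-a.e. $x$,
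$$\mu(Q_j(x))\ge2^{-j(n-\varepsilon)}\quad\text{for infinitely many }j.$$
The set of such $x$ can be covered by arbitrarily small disjoint dyadic cubes with $\sum(\text{side})^{n-\varepsilon}\le1$. Its Hausdorff dimension is thus at most $n-\varepsilon$. Taking the union over the finitely many charts, we see that (1) fails. ∎

## 7. Absolute continuity implies Lattès

We use the invariant conformal structure of Iwaniec and Martin ([IM1]; see [OP1, Section 4] for manifolds). It is a measurable Riemannian metric $G$ on $M$, uniformly comparable to the given metric and with the same volume form, such that $f^*G=J_f^{2/n}G$ almost everywhere.

Assume $\mu=w\,\mathrm{vol}$. Call a nonconstant quasiregular map $u\colon\mathbb R^n\to M$ *developing* if $u^*\mu=\mathcal L$ and $u^*G$ is almost everywhere a scalar multiple of the Euclidean metric.

**Lemma 8.** A developing map exists.

*Proof.* By Proposition 4 and absolute continuity, there is a point $x$ that has infinitely many good scales, is a Lebesgue point of both $w$ and $G$, and has $w(x)>0$. Let $S\colon\mathbb R^n\to(T_xM,G(x))$ be an orientation-preserving linear isometry. For good scales $j$, put
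$$\psi_j(z)=\exp_x(2^{-j}Sz),\qquad\Theta_j=f^{\tau_j(x)-1}\circ\psi_j.$$
These maps have a common dilatation bound on balls exhausting $\mathbb R^n$.

*Convergence.* By the Lebesgue point property, $\Theta_j^*\mu=c_jw_j\mathcal L$ with constants $c_j>0$ and $w_j\to1$ in $L^1_{\rm loc}(\mathbb R^n)$. By Proposition 4, a subsequence of $(\Theta_j)$ converges near $0$ to a nonconstant map. Along it, Lemma 7 gives $c_j\to c\in(0,\infty)$.

This subsequence is normal on all of $\mathbb R^n$. Otherwise (Q5) gives a nonconstant limit $\Psi$ of $\Theta_j(z_j+s_j\,\cdot)$, with $z_j$ bounded and $s_j\to0$. For each $R$ we have $\Theta_j^*\mu(B(z_j,Rs_j))\to0$, so $\Psi^*\mu=0$ by (Q3). This is impossible, since $\Psi$ omits only finitely many points and $\mu$ has no atoms.

We thus obtain a nonconstant limit $\Theta\colon\mathbb R^n\to M$ with $\Theta^*\mu=c\mathcal L$.

*Conformality.* Let $z\notin\mathcal B_\Theta$, and let $v$ be the local inverse of $\Theta$ at $z$, defined near the closure of a small ball $V$ about $\Theta(z)$. By stability of degree, for large $j$ the maps $\Theta_j$ have inverse branches $v_j$ on $V$ converging uniformly to $v$. Their energies are bounded, so they also converge weakly in $W^{1,n}(V)$.

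Let $\|\cdot\|_G$ be the operator norm from $(T_yM,G(y))$ to Euclidean space. The metric $\Theta_j^*G$ is pointwise proportional to $\psi_j^*G$. Hence
$$\|Dv_j\|_G^n=(\kappa_j\circ v_j)J_{v_j},$$
where $\kappa_j$ is the pointwise dilatation of the identity map from $\psi_j^*G$ to the Euclidean metric. The functions $\kappa_j$ are uniformly bounded. They tend to 1 locally in measure, because $x$ is a Lebesgue point of $G$. By weak lower semicontinuity and change of variables,
$$\int_V\|Dv\|_G^n\le\liminf_j\int_{v_j(V)}\kappa_j\,d\mathcal L\le\mathcal L(v(\overline V))=\int_VJ_v.$$
Pointwise, $\|Dv\|_G^n\ge J_v>0$ almost everywhere, with equality only where $Dv$ is conformal. So $Dv$ is conformal almost everywhere.

Since $\mathcal B_\Theta$ is null, $\Theta^*G$ is a multiple of the Euclidean metric almost everywhere. Precomposing with a dilation makes $c=1$. ∎

**Lemma 9.** Let $u,v$ be developing maps with $u(a)=v(b)$, where $a\notin\mathcal B_u$ and $b\notin\mathcal B_v$. Then $u=v\circ\gamma$ on $\mathbb R^n$ for an orientation-preserving isometry $\gamma$ with $\gamma(a)=b$.

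*Proof.* Near $a$, the map $v^{-1}\circ u$ is quasiconformal, has conformal derivative almost everywhere, and preserves $\mathcal L$. Its derivative therefore lies in $SO(n)$ almost everywhere. By Liouville's theorem it is the restriction of an isometry $\gamma$. (For $n=2$, it is holomorphic with derivative of modulus one.)

The developing maps $u$ and $v'=v\circ\gamma$ agree near $a$. The set $\Omega=\mathbb R^n\setminus(\mathcal B_u\cup\mathcal B_{v'})$ is dense and connected, since its complement is closed and has topological dimension at most $n-2$.

The points of $\Omega$ near which $u=v'$ form a nonempty open set. Let $z\in\Omega$ lie in its closure. Then $u(z)=v'(z)$, and the local map $(v')^{-1}\circ u$ at $z$ is an isometry, by the first paragraph. It is the identity on an open set, so it is the identity near $z$. Hence $u=v'$ on $\Omega$, and so everywhere. ∎

**Proof of (2)⇒(3) in Theorem D.** Let $\Theta$ be a developing map. Let $\Gamma$ be the group of orientation-preserving isometries $\gamma$ with $\Theta\circ\gamma=\Theta$. It is discrete, because $\Theta$ is injective on some ball.

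Suppose $\Theta(a)=\Theta(b)$. Since $\Theta$ is open and $\Theta(\mathcal B_\Theta)$ is null, there are non-branch points $a_i\to a$ and $b_i\to b$ with $\Theta(a_i)=\Theta(b_i)$. Lemma 9 gives $\gamma_i\in\Gamma$ with $\gamma_i(a_i)=b_i$. A subsequential limit belongs to $\Gamma$ and sends $a$ to $b$. So the fibres of $\Theta$ are the $\Gamma$-orbits.

Let $F$ be an open Dirichlet domain for $\Gamma$. The map $\Theta$ is injective on $F$, so $\mathcal L(F)=\mu(\Theta F)\le1$. A nonempty open convex set of finite volume is bounded, so $\Gamma$ is cocompact. The image of $\Theta$ is then compact and open, and hence equals $M$.

Put $\lambda=d^{1/n}$. Since $f^*\mu=d\cdot\mu$ and $f$ is conformal for $G$, the map $u(z)=f(\Theta(z/\lambda))$ is developing. Apply Lemma 9 at a value outside $u(\mathcal B_u)\cup\Theta(\mathcal B_\Theta)$. It gives $u=\Theta\circ\gamma$ for an isometry $\gamma$. Thus
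$$f\circ\Theta=\Theta\circ A,\qquad A(z)=\gamma(\lambda z).$$
Moving the origin to the fixed point of $A$ makes $A$ linear. For $\gamma'\in\Gamma$ we have
$$\Theta A\gamma'A^{-1}=f\Theta\gamma'A^{-1}=f\Theta A^{-1}=\Theta,$$
so $A\Gamma A^{-1}\subset\Gamma$. ∎

**Proof of (3)⇒(2)⇒(1).** Given a Lattès structure, let $F$ be a Dirichlet domain and put $m=\Theta_*(\mathcal L|_F)/\mathcal L(F)$. This is an absolutely continuous probability measure with $\Theta^*m=\mathcal L/\mathcal L(F)$. Hence
$$\Theta^*f^*m=A^*\Theta^*m=(\det A)\,\Theta^*m.$$
So $f^*m=(\det A)m$, and comparing total masses gives $\det A=d$. By the remark ending Section 3, $m=\mu$. This proves (2).

If (2) holds, every set of full $\mu$-measure has positive volume, which gives (1). ∎

## 8. Which manifolds carry such maps

**Proof of Corollary E.** By [K1, Theorem 1.2], $\mu\ll\mathrm{vol}$. Theorem D then shows that $f$ is a chaotic Lattès map. In particular, $M$ has a crystallographic uniformization.

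Conversely, let $\Theta$ be a crystallographic uniformization with group $\Gamma$. By Bieberbach's theorem, the translations in $\Gamma$ form a lattice $T$ of finite index $s$. Write representatives of $\Gamma/T$ as $z\mapsto Oz+b_O$, and move the origin to $s^{-1}\sum_O b_O$. Summing the relation $b_{OO'}\equiv b_O+Ob_{O'}\pmod T$ over $O'$ shows that all translation parts now lie in $s^{-1}T$.

Hence $A=(s+1)\,\mathrm{id}$ satisfies $A\Gamma A^{-1}\subset\Gamma$. By the Lattès construction [AKP, Theorem 2.3], $A$ descends to a uniformly quasiregular map of $M$. Its degree is $(s+1)^n$. ∎

**Proof of Corollary F.** If $b_2(M)\le1$, then Freedman's theorem [Fr] shows that the smooth manifold $M$ is homeomorphic to $S^4$ or $\mathbb{CP}^2$. Suppose $b_2(M)\ge2$. By Corollary E, $M$ is homeomorphic to $\mathbb R^4/\Gamma$, a finite quotient of a torus. So $H^2(M;\mathbb R)\cong(\Lambda^2\mathbb R^4)^\Gamma$.

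We use Armstrong's theorem [Ar]: the quotient of a simply connected manifold by a properly discontinuous group is simply connected exactly when the group is generated by elements with fixed points. Thus $\Gamma$ is generated by its point stabilizers.

Let $H\subset SO(4)$ be such a stabilizer. The cone over $S^3/H$ is a manifold at its vertex, so $S^3/H$ is simply connected. By Armstrong's theorem again, $H$ is generated by elements with a fixed point on $S^3$. These are rotations about 2-planes. So $\Gamma$ is generated by nontrivial rotations about affine 2-planes.

Choose coordinates in which one generator rotates the $e_1e_2$-plane. Its invariant bivectors are spanned by $e_1\wedge e_2$ and $e_3\wedge e_4$. Since $b_2\ge2$, every generator has this same space of invariant bivectors. The only decomposable elements of this space are multiples of $e_1\wedge e_2$ or of $e_3\wedge e_4$. Hence each generator acts on only one factor of $\mathbb R^2\times\mathbb R^2$.

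Therefore $\Gamma=\Gamma_1\times\Gamma_2$, and $M$ is homeomorphic to a product of closed surfaces. Being simply connected, it is $S^2\times S^2$.

For existence, let $\Gamma_0=\{z\mapsto\pm z+\omega:\omega\in\mathbb Z[i]\}$, so that $\mathbb C/\Gamma_0=S^2$.

- The group $\Gamma_0\times\Gamma_0$ has quotient $S^2\times S^2$.
- Adjoining the exchange of the factors gives $\mathrm{Sym}^2S^2=\mathbb{CP}^2$.
- The orientation-preserving subgroup of the group generated by reflections in the faces of a 4-cube gives the double of the cube, which is $S^4$.

Each quotient is a PL 4-manifold, so it has a compatible smooth structure. In that structure the quotient map is periodic, piecewise smooth, nondegenerate and orientation-preserving, hence quasiregular. The construction in the proof of Corollary E then provides the required self-map. ∎
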